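\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\Acal{\mathcal A}\def\Xcal{\mathcal X}\def\Ocal{\mathcal O}
\def\cc{\mathbf c}\def\ee{\mathbf e}\def\ff{\mathbf f}\def\gg{\mathbf g}
\def\hh{\mathbf h}\def\xx{\mathbf x}\def\yy{\mathbf y}
\def\tr{\mathrm{tr}}\def\ve{\varepsilon}

\title{Stretch factors of cluster transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
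\begin{abstract}
We determine how the compatibility degree of Fu and Gyoda grows when a mutation loop of a skew-symmetrizable cluster algebra is iterated. The growth is either at most polynomial or of order $m^d\lambda^m$. The stretch factor $\lambda$ equals the dynamical degree of the cluster $\Xcal$-transformation, and it is computed by a finite piecewise linear eigenvalue problem. We prove that a real number greater than $1$ is a stretch factor if and only if it is a bi-Perron unit. In particular, the Bellon--Viallet conjecture, which fails for general birational maps, holds for all cluster $\Xcal$-transformations. As applications, we obtain the entropy formula conjectured by Fordy and Hone for recurrences of period one, and the vanishing of entropy conjectured by Galashin and Pylyavskyy for bipartite $T$-systems.
\end{abstract}
\maketitle

\section{Introduction}
\emph{Cluster algebras} \cite{fzi} are built from seeds by an operation called \emph{mutation}. A sequence of mutations which restores the exchange matrix, up to relabeling, is a \emph{mutation loop}. It acts on the cluster complex, and it defines two birational maps, the \emph{cluster $\Acal$- and $\Xcal$-transformations} \cite{fg,ass}. Mapping classes of marked surfaces, the Somos-4 and Somos-5 recurrences, and $T$- and $Y$-systems all arise in this way.

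The \emph{compatibility degree} $(x\parallel x')$ of two cluster variables was introduced by Fu and Gyoda \cite{fug} and extended to cluster monomials by Cao \cite{cao}. For a marked surface, it is the intersection number of tagged arcs \cite{y}. Thurston \cite{t1} showed that intersection numbers grow under a pseudo-Anosov mapping class at an exponential rate $\lambda$, the \emph{stretch factor}, which is an algebraic integer. Fried \cite{fr} proved that $\lambda$ is a \emph{bi-Perron unit}, that is, an algebraic unit all of whose conjugates lie in the annulus $\lambda^{-1}\le|z|\le\lambda$, and he asked for a converse up to powers. It is natural to ask what remains of this theory when the surface is replaced by an arbitrary cluster algebra.

A parallel question comes from discrete integrable systems. The \emph{algebraic entropy} of a birational map is the logarithm of the growth rate of the degrees of its iterates. Bellon and Viallet \cite{bv} conjectured that this rate is an algebraic integer. This is true in dimension $2$ \cite{df}, but the rate can be transcendental in dimension $3$ \cite{bdjk}. For cluster transformations, Fordy and Hone \cite{fh} and Galashin and Pylyavskyy \cite{gp} studied two large families and formulated conjectures on their entropy. Ishibashi \cite{i1,i2} developed the analogy with mapping class groups. The closest earlier work is that of Ishibashi and Kano \cite{ik}. For mutation loops satisfying a hypothesis called \emph{sign stability}, they bounded both entropies by the spectral radii of an integer matrix and of its inverse. Their bounds agree under a palindromicity conjecture.

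In this paper we treat all mutation loops, with no hypothesis. Let $a_m$ be the total compatibility degree between a cluster and its image under the $m$th power of a mutation loop $\phi$, and call $\lambda(\phi)=\lim(1+a_m)^{1/m}$ the \emph{stretch factor} of $\phi$. Our main result (Theorem \ref{spectrum}) is the equality
\[
\{\text{stretch factors of mutation loops}\}=\{1\}\cup\{\text{bi-Perron units}\}.
\]
Thus both Fried's theorem and its converse hold for cluster algebras, and no power is needed. This is a counterpart of the theorems of Lind \cite{l} for nonnegative matrices and of Thurston \cite{t2} for automorphisms of free groups.

The proof gives more. First, $a_m$ is either bounded by a polynomial or of order $m^d\lambda(\phi)^m$ (Theorem \ref{growth}). Second, $\lambda(\phi)$ is read off from the eigenvectors of the tropicalization of $\phi$ (Theorem \ref{eigen}), so it can be computed exactly (Corollary \ref{algorithm}). Third, $\log\lambda(\phi)$ is the entropy of the $\Xcal$-transformation, and it is the larger of the entropies of the $\Acal$-transformation and its inverse (Theorem \ref{entropy}). We deduce the conjecture of Fordy and Hone (Theorem \ref{FH}) and the zero entropy conjecture of Galashin and Pylyavskyy (Theorem \ref{GP}). We are not aware of earlier complete proofs of either.

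As in \cite{ik}, we follow the signs of the $c$-vectors along the loop. The new observation is that these signs need not stabilize for the method to work. A change of sign in time is a change of sign under a move of the initial seed, and by \cite{nz} this can happen only to a short $c$-vector. The dynamics is therefore linear up to a polynomial error (Theorem \ref{linear}). Two finer questions remain open: whether the error can be removed (Conjecture \ref{periodic}), and whether an $\Acal$-transformation always has the same entropy as its inverse (Remark \ref{exception}).

Section 2 collects the results on cluster algebras that we use. Section 3 describes the growth of the compatibility degree. In Section 4, we compare the stretch factor with tropical eigenvalues and with the algebraic entropy. In Section 5, we realize every bi-Perron unit. Section 6 contains the two applications and an example.

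\section{Preliminaries}
\subsection{$c$-vectors, $g$-vectors, and $f$-vectors}
Our conventions are those of \cite{fziv,fug}. Let $B=(b_{ij})$ be a skew-symmetrizable integer matrix of order $n$, and write $[b]_+=\max(b,0)$. Let $S=\mathrm{diag}(s_1,\dots,s_n)$ be the positive integer matrix such that $SB$ is skew-symmetric and the $s_i$ are relatively prime on each connected component of $B$. It is unchanged by mutation. We use trivial coefficients for the cluster variables, so that the exchange relation is
\begin{equation}\label{exchange}
x_kx_k'=\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[-b_{ik}]_+},
\end{equation}
and we take the variables $y_{j;t}$ in the universal semifield.

For vertices $t_0,t$ of the $n$-regular tree with $B_{t_0}=B$, let $C_t^{B;t_0}$, $G_t^{B;t_0}$ and $F_t^{B;t_0}$ be the matrices whose columns are the $c$-, $g$- and $f$-vectors at $t$. The $f$-vector $\ff_{j;t}$ lists the degrees of the $F$-polynomial $F_{j;t}$ in $y_1,\dots,y_n$. The separation formulas \cite{fziv} read
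\begin{equation}\label{separation}
x_{j;t}=\xx^{\gg_{j;t}}F_{j;t}(\hat y_1,\dots,\hat y_n),\qquad
y_{j;t}=\yy^{\cc_{j;t}}\prod_iF_{i;t}(\yy)^{b_{ij;t}},
\end{equation}
where $\hat y_j=\prod_ix_i^{b_{ij}}$. Under the mutation at $t$ in direction $k$, we have $\cc_k'=-\cc_k$, $\ff_j'=\ff_j$ for $j\ne k$, and
\begin{align}
\cc_j'&=\cc_j+[b_{kj;t}]_+\cc_k+b_{kj;t}[-\cc_k]_+\qquad(j\neq k),\label{crec}\\
\ff_k'&=-\ff_k+\max\Big([\cc_k]_++\sum_i[b_{ik;t}]_+\ff_i,\ [-\cc_k]_++\sum_i[-b_{ik;t}]_+\ff_i\Big).\label{frec}
\end{align}
We use the following known results.

\begin{theorem}\label{known}
\noindent
\begin{itemize}
\item[(1)] {\rm(\cite{ghkk,nz})} Each $C$-matrix lies in $GL_n(\ZZ)$, and each $c$-vector is either nonnegative or nonpositive. The $F$-polynomials have nonnegative coefficients and constant term $1$. A cluster variable is determined by its $g$-vector.
\item[(2)] {\rm(\cite[Theorem 1.2]{nz}, \cite[Theorem 3.10]{fwg})} We have $(G_t^{B;t_0})^\top=C_{t_0}^{B_t^\top;t}$ and $(F_t^{B;t_0})^\top=F_{t_0}^{B_t^\top;t}$.
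\item[(3)] {\rm(\cite[Theorem 2.8]{fwg})} We have $C_t^{-B;t_0}=C_t^{B;t_0}+F_t^{B;t_0}B_t$.
\item[(4)] {\rm(\cite[Proposition 1.4]{nz})} Let $t_1$ be adjacent to $t_0$ in direction $k$. Then $C_t^{\mu_k(B);t_1}=JC_t^{B;t_0}$, where $J$ is obtained from the identity matrix by replacing the $(k,k)$ entry with $-1$ and the $(k,j)$ entry with $[\eta b_{kj}]_+$ for $j\ne k$. Here $\eta$ is a sign depending on $t$.
\item[(5)] {\rm(\cite[Theorem 11]{cl})} The Laurent expansion of a cluster variable other than $x_k$ contains a monomial in which $x_k$ has exponent at most $0$.
\item[(6)] {\rm(\cite{ckq})} The $F$-polynomials of the non-initial cluster variables are irreducible and pairwise distinct.
\end{itemize}
\end{theorem}

By (1), each $c$-vector has a \emph{sign} in $\{\pm1\}$.

\subsection{Compatibility degree}
For $x=x_{i;t}$ and $x'=x_{j;t'}$, the \emph{compatibility degree} $(x\parallel x')$ is the $(i,j)$ entry of $F_{t'}^{B_t;t}$. It depends only on $x$ and $x'$ \cite[Theorem 3.3]{fug}, and it has the symmetry property \cite[Proposition 4.14]{fug}
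\begin{equation}\label{symmetry}
s_i(x\parallel x')=s_j(x'\parallel x).
\end{equation}

\begin{lemma}\label{gbound}
If a cluster variable $x$ has $g$-vector $(g_j)$ and $f$-vector $(f_j)$, then $|g_k|\le\max(1,\sum_j|b_{kj}|f_j)$ for every $k$.
\end{lemma}
\begin{proof}
By \eqref{separation}, each exponent of $x_k$ in $x$ has the form $g_k+\sum_jb_{kj}p_j$ with $0\le p_j\le f_j$. Hence Theorem \ref{known} (5) gives $g_k\le\sum_j|b_{kj}|f_j$, unless $x=x_k$ and $g_k=1$. Now mutate the initial seed in direction $k$. This changes the sign of $g_k$, by Theorem \ref{known} (2). It preserves $|b_{kj}|$, and it preserves $f_j=(x_j\parallel x)$ for $j\neq k$. So the same bound holds for $-g_k$.
\end{proof}

\subsection{Mutation loops}
We also allow a seed to be relabeled by a permutation. Relabeling the seed at $t$ permutes the columns of the $C$-, $G$- and $F$-matrices, and relabeling the initial seed permutes their rows.

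\begin{definition}
A \emph{mutation loop} of $B$ is a composition $\phi=\sigma\mu_{k_\ell}\cdots\mu_{k_1}$ of mutations and a relabeling $\sigma$ such that $\phi(B)=B$.
\end{definition}

For $m\in\ZZ$, we write $x_{j;m}$, $y_{j;m}$, $C_m$, $G_m$, $F_m$ for the data of the seed obtained from the initial one by $\phi^m$. The \emph{cluster transformations} of $\phi$ are the birational maps $\phi_\Acal=(x_{1;1},\dots,x_{n;1})$ and $\phi_\Xcal=(y_{1;1},\dots,y_{n;1})$ of $\CC^n$. Their $m$th iterates have the components $x_{j;m}$ and $y_{j;m}$. We set
\[
a_m=\sum_{i,j}(x_{i;0}\parallel x_{j;m}),
\]
which is the sum of the entries of $F_m$.

From now on, $\|\cdot\|$ is the maximum of the absolute values of the entries. The constants implied by $O$ and $\asymp$ are independent of $m$, and $u_m\asymp u_m'$ means that $u_m=O(u_m')$ and $u_m'=O(u_m)$. We have
\begin{equation}\label{compare}
a_{-m}\asymp a_m,\qquad \|G_m\|=O(1+a_m),\qquad \|C_m\|=O(1+a_m).
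\end{equation}
Indeed, $F_{-m}$ has the entries $(x_{i;m}\parallel x_{j;0})$, so the first relation follows from \eqref{symmetry}. The second is Lemma \ref{gbound}. The third follows from that lemma for $B^\top$ and Theorem \ref{known} (2).

\section{Growth of the compatibility degree}
We fix a mutation loop $\phi$ of $B$. The aim of this section is the following theorem.

\begin{theorem}\label{growth}
\noindent
\begin{itemize}
\item[(1)] The sequence $(a_m)$ is bounded if and only if $\phi_\Acal$ has finite order.
\item[(2)] Either $a_m=O(m^D)$ for some $D$, or $a_m\asymp m^d\lambda^m$ for a real number $\lambda>1$ and an integer $d\ge0$, as $m\to\infty$.
\end{itemize}
\end{theorem}

\begin{definition}
The \emph{stretch factor} of $\phi$ is $\lambda(\phi)=\lim_{m\to\infty}(1+a_m)^{1/m}$.
\end{definition}

The limit exists by Theorem \ref{growth}, and $\lambda(\phi^{-1})=\lambda(\phi)$ by \eqref{compare}.

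\subsection{The piecewise linear recursion}
Let $c,f\in\RR^n$ be row vectors, and put $\bar c=c+fB_t$. Guided by \eqref{crec} and \eqref{frec}, we define the mutation of $(c,f)$ at $t$ in direction $k$ by $c_k'=-c_k$, $f_j'=f_j$ for $j\ne k$, and
\begin{equation}\label{psi}
\begin{aligned}
c_j'&=c_j+[b_{kj;t}]_+c_k+b_{kj;t}[-c_k]_+\qquad(j\ne k),\\
f_k'&=-f_k+\sum_i[-b_{ik;t}]_+f_i+[-c_k]_++[\bar c_k]_+.
\end{aligned}
\end{equation}
Composing these maps along $\phi$, together with the relabeling, we get a piecewise linear map $\Psi\colon\RR^{2n}\to\RR^{2n}$. We apply functions on $\RR^{2n}$ to matrices row by row. Then $Z_m=(C_m\ F_m)$ satisfies $Z_{m+1}=\Psi(Z_m)$.

Let $h_1,\dots,h_{2\ell}\colon\RR^{2n}\to\RR$ be the values of $c_{k_s}$ and $\bar c_{k_s}$ just before the $s$th mutation, for $s=1,\dots,\ell$. By Theorem \ref{known} (3), the column vector $\hh_r(m)=h_r(Z_m)$ is a $c$-vector for the initial matrix $B$ or $-B$. We denote its sign by $\ve_r(m)$.

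Given $\ve\in\{\pm1\}^{2\ell}$, we replace each of $[-c_k]_+$ and $[\bar c_k]_+$ in \eqref{psi} by the linear expression which is valid when $\ve_rh_r\ge0$ for the corresponding $r$. This turns $\Psi$ into a linear map $z\mapsto zE_\ve$ with $E_\ve\in GL_{2n}(\ZZ)$, and it turns $h_r$ into a linear form $h_r^\ve$. Each replacement makes an error of exactly $[-\ve_rh_r]_+$. By induction on $s$, there is a constant $K$ such that
\begin{equation}\label{error}
\|\Psi(z)-zE_\ve\|+\sum_r|h_r(z)-h_r^\ve(z)|\le K\sum_r[-\ve_rh_r(z)]_+,
\end{equation}
and
\begin{equation}\label{cone}
\Psi(z)=zE_\ve\quad\text{whenever }\ve_rh_r^\ve(z)\ge0\text{ for all }r.
\end{equation}

We call a sequence of vectors \emph{expanding} if it is a finite sum $\sum_\nu p_\nu(m)\nu^m$, where the $\nu$ are distinct complex numbers with $|\nu|>1$ and the $p_\nu$ are polynomials. The zero sequence is allowed. We will deduce Theorem \ref{growth} from the following statement.

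\begin{theorem}\label{linear}
There are $\ve\in\{\pm1\}^{2\ell}$, an integer $D$ and an expanding sequence $(\xi_m)$ of real matrices such that, as $m\to\infty$,
\[
Z_m=\xi_m+O(m^D),\qquad \xi_{m+1}=\xi_mE_\ve.
\]
Moreover, for each $r$, either $\ve_r(m)=\ve_r$ for all large $m$, or $\hh_r(m)=O(m^D)$.
\end{theorem}

\subsection{Changes of sign}
The next lemma is the key to the paper.

\begin{lemma}\label{slow}
There is a constant $K$ with the following property. If $m,m'\ge0$ and $\ve_r(m)\neq\ve_r(m')$, then $\|\hh_r(m)\|\le K^{|m-m'|}$.
\end{lemma}
\begin{proof}
The statement is the same for $B$ and $-B$, so we may assume that $\hh_r$ is a $c$-vector for $B$. It suffices to bound both $\hh_r(m)$ and $\hh_r(m')$ when $m'=m+j$ with $j>0$.

Regard $\hh_r(m+j)$ as a $c$-vector of a fixed seed, and move the initial seed along $\phi^j$, one mutation or relabeling at a time. Since $\phi^j(B)=B$, the vector obtained at the end is $\hh_r(m)$. By Theorem \ref{known} (4), each move multiplies the vector by a matrix from a finite subset of $GL_n(\ZZ)$ which depends only on $\phi$ and $B$.

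Some move changes the sign of the vector. It cannot be a relabeling, so it is a mutation, say in direction $k$. This move changes only the $k$th entry. By sign-coherence, all the other entries vanish. A column of a matrix in $GL_n(\ZZ)$ is primitive, so the vector at this moment is $\pm\ee_k$. Both $\hh_r(m)$ and $\hh_r(m+j)$ are obtained from it by at most $(\ell+1)j$ matrices from our finite set, or by their inverses.
\end{proof}

We also need two elementary facts. Let $T$ be the shift operator, $(Tz)_m=z_{m+1}$.

\begin{lemma}\label{sequences}
\noindent
\begin{itemize}
\item[(1)] If $P$ is a monic polynomial and $P(T)z$ is bounded, then $z_m$ is the sum of an expanding sequence and $O(m^{\deg P})$.
\item[(2)] Let $\xi_m=\sum p_\nu(m)\nu^m$ be a nonzero expanding sequence. Let $\lambda$ be the largest $|\nu|$ with $p_\nu\ne0$, and let $d$ be the largest degree of $p_\nu$ with $|\nu|=\lambda$. Then there is an $L$ such that $\max_{0\le j<L}\|\xi_{m+j}\|\asymp m^d\lambda^m$.
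\end{itemize}
\end{lemma}
\begin{proof}
For (1), we factor $P$ and use induction. Suppose that $(T-\nu)z=\xi+u$, where $\xi$ is expanding and $u_m=O(m^D)$. The operator $T-\nu$ is surjective on expanding sequences, so we may assume that $\xi=0$. If $|\nu|\le1$, then $z_m=O(m^{D+1})$. If $|\nu|>1$, then $z_m+\sum_{j\ge0}\nu^{-j-1}u_{m+j}$ is a constant multiple of $\nu^m$, and the sum is $O(m^D)$.

For (2), we have $m^{-d}\lambda^{-m}\xi_m=\sum_{|\nu|=\lambda}\alpha_\nu(\nu/\lambda)^m+o(1)$, where the $\alpha_\nu$ are not all zero. Let $L$ be the number of terms of this sum. By the Vandermonde determinant, its values at $m,\dots,m+L-1$ determine the vectors $\alpha_\nu(\nu/\lambda)^m$ through a linear map independent of $m$. These vectors have constant norms, which gives the lower bound. The upper bound is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $P$ be the product of the characteristic polynomials of all the matrices $E_\eta$, $\eta\in\{\pm1\}^{2\ell}$, and let $D=\deg P$.

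Fix $m\ge0$, and put $\eta=(\ve_r(m))_r$. Let $0\le j\le D$. If $\ve_r(m+j)=\eta_r$, then $[-\eta_r\hh_r(m+j)]_+=0$. Otherwise, $\hh_r(m+j)=O(1)$ by Lemma \ref{slow}. Therefore \eqref{error} gives
\[
Z_{m+j}=Z_mE_\eta^j+O(1),\qquad \hh_r(m+j)=h_r^\eta(Z_mE_\eta^j)+O(1)\qquad(0\le j\le D),
\]
uniformly in $m$. Since $P(E_\eta)=0$, the sequences $P(T)Z$ and $P(T)\hh_r$ are bounded. By Lemma \ref{sequences} (1), each of $Z_m$ and $\hh_r(m)$ is an expanding sequence plus $O(m^D)$. The expanding part is unique by Lemma \ref{sequences} (2), and hence it is real. Let $\xi_m$ be the expanding part of $Z_m$.

Suppose that $\ve_r(m)\ne\ve_r(m+1)$ for infinitely many $m$. For such $m$ and any fixed $L$, Lemma \ref{slow} bounds $\hh_r(m+j)$ for $0\le j<L$, independently of $m$. By Lemma \ref{sequences} (2), the expanding part of $\hh_r$ is zero, that is, $\hh_r(m)=O(m^D)$. For such $r$ we choose $\ve_r$ arbitrarily. For the other $r$, we let $\ve_r$ be the eventual value of $\ve_r(m)$. Then
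\begin{equation}\label{negative}
[-\ve_r\hh_r(m)]_+=O(m^D)\quad\text{for all }r.
\end{equation}
By \eqref{error}, we get $Z_{m+1}-Z_mE_\ve=O(m^D)$. So the expanding sequence $\xi_{m+1}-\xi_mE_\ve$ is $O(m^D)$, and it must vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
If $(a_m)$ is bounded, then so is $(G_m)$ by \eqref{compare}. Thus $G_m=G_{m'}$ for some $m\neq m'$, and $\phi_\Acal^m=\phi_\Acal^{m'}$ by Theorem \ref{known} (1). Conversely, if $\phi_\Acal$ has finite order, then $(a_m)$ is periodic. This proves (1).

By \eqref{compare}, we have $\|Z_m\|\asymp1+a_m$. If $\xi=0$ in Theorem \ref{linear}, then $a_m=O(m^D)$. Otherwise, Lemma \ref{sequences} (2) gives $\max_{0\le j<L}\|Z_{m+j}\|\asymp m^d\lambda^m$. Since $\|\Psi(z)\|=O(\|z\|)$, this maximum is $\asymp\|Z_m\|$. This proves (2).
\end{proof}

\begin{corollary}\label{Psieigen}
If $\lambda=\lambda(\phi)>1$, then there is a nonzero $z\in\RR^{2n}$ with $\Psi(z)=\lambda z$.
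\end{corollary}
\begin{proof}
Write $\xi_m=\sum p_\nu(m)\nu^m$, and let $d$ be as in Lemma \ref{sequences} (2). Let $\alpha$ be the coefficient of $m^d$ in $p_\lambda$, or zero if $\lambda$ does not occur. Then
\[
\alpha=\lim_{M\to\infty}\frac1M\sum_{m=1}^Mm^{-d}\lambda^{-m}Z_m.
\]
The entries of $F_m$ add up to $a_m\asymp m^d\lambda^m$, so $\alpha\ne0$. Comparing the coefficients of $m^d\lambda^m$ in $\xi_{m+1}=\xi_mE_\ve$, we obtain $\alpha E_\ve=\lambda\alpha$. By \eqref{error} and \eqref{negative}, the entries of $\ve_rh_r^\ve(Z_m)$ are bounded below by $-O(m^D)$. Averaging as above gives $\ve_rh_r^\ve(\alpha)\ge0$. By \eqref{cone}, any nonzero row of $\alpha$ is a vector $z$ as required.
\end{proof}

We do not know how to remove the error term in Theorem \ref{linear}. The following statement would imply that $Z_m$ satisfies a linear recurrence. For the degrees of general birational maps, there is no such recurrence \cite{hp}.

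\begin{conjecture}\label{periodic}
Each sequence $(\ve_r(m))_{m\ge0}$ is eventually periodic.
\end{conjecture}

\section{Stretch factors versus tropical eigenvalues}
\subsection{Tropical eigenvalues}
For a row vector $v\in\RR^n$, the tropical version of \eqref{exchange} is
\begin{equation}\label{tropical}
v_k'=-v_k+\max\Big(\sum_i[b_{ik}]_+v_i,\ \sum_i[-b_{ik}]_+v_i\Big).
\end{equation}
Composing these maps along $\phi$, we get a piecewise linear bijection $\phi_\tr$ of $\RR^n$. Its linear pieces lie in $GL_n(\ZZ)$, and $\Psi(0,v)=(0,\phi_\tr(v))$.

\begin{definition}
A real number $\rho>0$ is a \emph{tropical eigenvalue} of $\phi$ if $\phi_\tr(v)=\rho v$ for some $v\ne0$.
\end{definition}

In \eqref{psi}, the vector $c$ evolves independently of $f$. Let $\phi_c$ be the resulting map of $\RR^n$. Since the $\hat y_j$ mutate in the same way as the $y_j$ \cite[Proposition 3.9]{fziv}, we have
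\begin{equation}\label{ensemble}
\phi_c(-vB)=-\phi_\tr(v)B,
\end{equation}
and the corresponding identity holds for a single mutation. Let $V_0=\{v\mid vB=0\}$. Adding an element of $V_0$ to $v$ shifts the two arguments of the maximum in \eqref{tropical} by the same amount. Hence $\phi_\tr$ restricts to a linear automorphism $\phi_0$ of $V_0$, and
\begin{equation}\label{shift}
\phi_\tr(v+u)=\phi_\tr(v)+\phi_0(u)\qquad(v\in\RR^n,\ u\in V_0).
\end{equation}
Every positive eigenvalue of $\phi_0$ is a tropical eigenvalue.

\begin{theorem}\label{eigen}
Put $\lambda=\lambda(\phi)$.
\begin{itemize}
\item[(1)] Every tropical eigenvalue lies in $[\lambda^{-1},\lambda]$.
\item[(2)] If $\lambda>1$, then $\lambda$ is a tropical eigenvalue or $\lambda^{-1}$ is an eigenvalue of $\phi_0$.
\item[(3)] If $\lambda>1$, then $\lambda$ is a bi-Perron unit of degree at most $n$.
\end{itemize}
In particular, $\lambda$ is the largest of the numbers $1$, $\rho$ and $\rho^{-1}$, where $\rho$ runs over the tropical eigenvalues.
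\end{theorem}

We prepare two lemmas. For $m\in\ZZ$, let $N_m$ be the largest norm of an exponent vector in the Laurent expansions of $x_{1;m},\dots,x_{n;m}$.

\begin{lemma}\label{lipschitz}
The largest norm of a linear piece of $\phi_\tr^m$ is $N_m$. Moreover, we have $N_m=O(1+a_{|m|})$ and $N_{-m}=O(N_m^{n-1})$.
\end{lemma}
\begin{proof}
By positivity, the $j$th component of $\phi_\tr^m$ is the support function of the Newton polytope of $x_{j;m}$. Its linear pieces are the vertices of this polytope, which proves the first claim. The second follows from \eqref{separation} and \eqref{compare}. The linear pieces of $\phi_\tr^{-m}$ are the inverses of those of $\phi_\tr^m$, so the third follows from Cramer's rule.
\end{proof}

\begin{lemma}\label{pairing}
Put $\langle c,u\rangle=\sum_jc_ju_j/s_j$. Then $\langle\phi_c(c),\phi_0(u)\rangle=\langle c,u\rangle$ for $c\in\RR^n$ and $u\in V_0$. Moreover, $\langle c,V_0\rangle=0$ if and only if $c=-vB$ for some $v$.
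\end{lemma}
\begin{proof}
The relabeling in $\phi$ preserves $S$, so it suffices to consider one mutation. Choose a sign $\eta$ with $\eta c_k\ge0$. Then $c_j'=c_j+[\eta b_{kj}]_+c_k$ for $j\ne k$. Since $uB=0$, we have $u_k'=-u_k+\sum_j[-\eta b_{jk}]_+u_j$. The identity $-b_{jk}/s_k=b_{kj}/s_j$ now gives $\langle c',u'\rangle=\langle c,u\rangle$. The last claim holds because $BS^{-1}$ is skew-symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Let $\phi_\tr(v)=\rho v$ with $v\neq0$ and $\rho>0$. For each $m\in\ZZ$, we have $\phi_\tr^m(v)=\rho^mv$. Choose a linear piece of $\phi_\tr^m$ whose closed domain contains $v$. It is a matrix in $GL_n(\ZZ)$ with the eigenvalue $\rho^m$. Taking $m=1$, we see that $\rho$ is a unit of degree at most $n$. For every conjugate $\rho'$ of $\rho$, the number $\rho'^{\,m}$ is an eigenvalue of the same matrix. Hence $|\rho'|^m=O(1+a_{|m|})$ by Lemma \ref{lipschitz}. Letting $m\to\pm\infty$, we obtain $\lambda^{-1}\le|\rho'|\le\lambda$. This proves (1), and it shows that (2) implies (3).

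To prove (2), take $z=(c,f)$ as in Corollary \ref{Psieigen}. If $c=0$, then $f\neq0$ and $\phi_\tr(f)=\lambda f$. So we assume that $c\ne0$. We have $\phi_c(c)=\lambda c$.

If the linear form $\langle c,\cdot\rangle$ is nonzero on $V_0$, then Lemma \ref{pairing} gives $\langle c,\phi_0(u)\rangle=\lambda^{-1}\langle c,u\rangle$. Thus $\lambda^{-1}$ is an eigenvalue of $\phi_0$.

Otherwise, $c=-vB$ with $v\notin V_0$. By \eqref{ensemble}, we have $\phi_\tr(v)=\lambda v+u$ with $u\in V_0$. If $\lambda$ is an eigenvalue of $\phi_0$, then we are done. If not, there is a $u'\in V_0$ with $\phi_0(u')-\lambda u'=-u$. Then $v+u'\ne0$, and $\phi_\tr(v+u')=\lambda(v+u')$ by \eqref{shift}.
\end{proof}

\begin{corollary}\label{algorithm}
\noindent
\begin{itemize}
\item[(1)] There is an algorithm which computes the algebraic number $\lambda(\phi)$ from $B$ and $\phi$. In particular, it is decidable whether $\lambda(\phi)=1$.
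\item[(2)] For each $n$, the stretch factors of all mutation loops of rank $n$ form a closed discrete subset of $[1,\infty)$.
\end{itemize}
\end{corollary}
\begin{proof}
The map $\phi_\tr$ is given by at most $2^\ell$ explicit integer matrices on explicit rational cones. For each positive eigenvalue of one of them, we decide by linear programming over a real number field whether its eigenspace meets the cone nontrivially. This lists the tropical eigenvalues and proves (1). Only finitely many algebraic integers of degree at most $n$ have all their conjugates in a given disk, which proves (2).
\end{proof}

\subsection{Algebraic entropy}
Let $\psi$ be a birational map of $\CC^n$, and let $\deg\psi$ be its degree as a map of $\mathbb P^n$. Up to a factor depending only on $n$, this is the largest degree of a numerator or denominator of a component of $\psi$, written in lowest terms. The \emph{dynamical degree} of $\psi$ is $\delta(\psi)=\lim(\deg\psi^m)^{1/m}$, and its \emph{algebraic entropy} is $\log\delta(\psi)$.

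\begin{theorem}\label{entropy}
Put $\lambda=\lambda(\phi)$.
\begin{itemize}
\item[(1)] We have $\deg\phi_\Xcal^m\asymp1+a_m$. In particular, $\delta(\phi_\Xcal)=\lambda$.
\item[(2)] We have $\max(\delta(\phi_\Acal),\delta(\phi_\Acal^{-1}))=\lambda$. Moreover, $\delta(\phi_\Acal)=1$ if and only if $\lambda=1$, and then $\deg\phi_\Acal^m$ grows at most polynomially.
\item[(3)] We have $\delta(\phi_\Acal)=\lambda$ if $\lambda$ is a tropical eigenvalue, or if $\phi_0$ and $\phi_0^{-1}$ have the same spectral radius. This equality always holds when $B$ has corank at most $2$.
\end{itemize}
\end{theorem}
\begin{proof}
The upper bound in (1) follows from \eqref{separation} and \eqref{compare}. By Theorem \ref{known} (1) and (6), there is no cancellation among the factors in the formula \eqref{separation} for $y_{j;m}$. So if $b_{ij}\ne0$, then the numerator or denominator of $y_{j;m}$ has degree at least that of the $i$th $F$-polynomial. If the $i$th row of $B$ is zero, then this $F$-polynomial has degree at most $1$. This gives the lower bound.

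We have $\deg\phi_\Acal^m\asymp N_m$ for $m\in\ZZ$. By Lemma \ref{lipschitz}, both $\delta(\phi_\Acal)$ and $\delta(\phi_\Acal^{-1})$ are at most $\lambda$, and one of them equals $1$ if and only if the other does. The same lemma shows that $\delta(\phi_\Acal)\ge\rho$ and $\delta(\phi_\Acal^{-1})\ge\rho^{-1}$ for each tropical eigenvalue $\rho$. It also shows that $\delta(\phi_\Acal)$ is at least the spectral radius of $\phi_0$. Now (2) and the first sentence of (3) follow from Theorems \ref{growth} and \ref{eigen}. Finally, $\phi_0$ is an automorphism of the lattice $V_0\cap\ZZ^n$. If this lattice has rank at most $2$, then $\phi_0$ and $\phi_0^{-1}$ have the same spectral radius.
\end{proof}

\begin{remark}\label{exception}
The only case in which Theorem \ref{entropy} does not determine $\delta(\phi_\Acal)$ is the one where $\lambda^{-1}$ is an eigenvalue of $\phi_0$ and $\phi_0$ has spectral radius less than $\lambda$. We know no such loop, but we have not excluded it. This is related to the palindromicity conjecture in \cite{ik}.
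\end{remark}

\section{Realization of stretch factors}
We now complete the proof of the main result.

\begin{theorem}\label{spectrum}
For a real number $\lambda>1$, the following are equivalent.
\begin{itemize}
\item[(1)] $\lambda$ is the stretch factor of a mutation loop.
\item[(2)] $\lambda$ is a bi-Perron unit.
\item[(3)] There is a mutation loop $\phi$ of an acyclic skew-symmetric matrix such that $\lambda=\lambda(\phi)=\delta(\phi_\Acal)=\delta(\phi_\Xcal)$.
\end{itemize}
\end{theorem}

The proof uses three lemmas. The first is a construction in the style of the periodic quivers of \cite{fm}.

\begin{lemma}\label{loop}
Let $q\ge1$ and $A(z)=\sum_{|j|<q}A_jz^j$, where the $A_j=A_{-j}$ are symmetric $2\times2$ matrices of nonnegative integers and $A_0$ has positive entries. Suppose that $\lambda>1$ and $A(\lambda)w=(\lambda^q+\lambda^{-q})w$ for a positive vector $w$. Then some acyclic quiver has a mutation loop whose tropical eigenvalues are exactly $\lambda$ and $\lambda^{-1}$.
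\end{lemma}
\begin{proof}
The vertices are the pairs $(a,i)$ with $a\in\{1,2\}$ and $0\le i<2q$. For $i<i'$, we draw $(A_{i'-i-q})_{ab}$ arrows from $(a,i)$ to $(b,i')$. The two vertices $(a,0)$ are non-adjacent sources. We mutate at both and rename them $(a,2q)$. There are now $(A_{i-q})_{ab}=(A_{q-i})_{ba}$ arrows from $(b,i)$ to $(a,2q)$, in agreement with the rule above. So the relabeling $i\mapsto i-1$ restores the quiver, and we obtain a mutation loop $\phi$.

The equation $\phi_\tr(v)=\rho v$ means that $v_{(a,i)}=\rho^iu_a$ for a vector $u$ with
\[
(\rho^q+\rho^{-q})u=[A(\rho)u]_+.
\]
This forces $u\ge0$, so the bracket can be dropped. By the Perron--Frobenius theorem, a nonzero solution exists if and only if the positive matrix $A(\rho)/(\rho^q+\rho^{-q})$ has spectral radius $1$. This matrix is invariant under $\rho\mapsto\rho^{-1}$. Its entries are strictly decreasing for $\rho\ge1$, because $\cosh(jx)/\cosh(qx)$ is strictly decreasing in $x\ge0$ for $0\le j<q$. Hence the spectral radius equals $1$ exactly when $\rho=\lambda^{\pm1}$.
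\end{proof}

We say that a bi-Perron unit $\lambda$ is \emph{strict} if each of its conjugates other than $\lambda^{\pm1}$ lies in the open annulus $\lambda^{-1}<|z|<\lambda$. The next argument is a variant of one of Boyd \cite{b}.

\begin{lemma}\label{power}
Every bi-Perron unit has a power which is strict.
\end{lemma}
\begin{proof}
Let $\Lambda_\pm$ be the set of conjugates of $\lambda$ of modulus $\lambda^{\pm1}$, and let $n_\pm=|\Lambda_\pm|$. These sets are stable under complex conjugation, so
\[
\prod_{\alpha\in\Lambda_\pm}\alpha^2=\lambda^{\pm2n_\pm}.
\]
Given $\nu\in\Lambda_\pm$, we apply to this identity a Galois automorphism $g$ with $g(\lambda)=\nu$. The right side becomes $\nu^{\pm2n_\pm}$, which has modulus $\lambda^{2n_\pm}$. This forces $g(\Lambda_\pm)\subset\Lambda_+$. For $\nu\in\Lambda_+$, we get $g(\Lambda_+)=\Lambda_+$, and hence $\nu^{2n_+}=\lambda^{2n_+}$. For $\nu\in\Lambda_-$, raising the identity to the power $n_+$ then gives $\nu^{-2n_+n_-}=\lambda^{2n_+n_-}$. So $\lambda^k$ is strict for $k=2n_+\max(n_-,1)$.
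\end{proof}

The last lemma uses lattice approximation, in the spirit of \cite{l}.

\begin{lemma}\label{matrix}
For every strict bi-Perron unit $\lambda$, there exist $q$, $A(z)$ and $w$ satisfying the hypotheses of Lemma \ref{loop}.
\end{lemma}
\begin{proof}
Put $t_j=\lambda^j+\lambda^{-j}$ and $\Ocal=\ZZ[t_1]$. Let $N$ be the degree of the algebraic integer $t_1$. For $j\geq1$, the number $t_j$ is a monic integer polynomial of degree $j$ in $t_1$. So $1,t_1,\dots,t_{N-1}$ is a basis of $\Ocal$. Let $U$ be the open cone in the algebra $\Ocal\otimes\RR$ consisting of the elements whose coordinates in this basis are all positive.

Let $\iota\colon\Ocal\otimes\RR\to\RR$ extend the inclusion $\Ocal\subset\RR$. Let $e$ be the idempotent of $\Ocal\otimes\RR$ which is sent to $1$ by $\iota$ and to $0$ by the other embeddings of $\Ocal$ in $\CC$. Any other embedding sends $t_q$ to $\nu^q+\nu^{-q}$ for a conjugate $\nu\ne\lambda^{\pm1}$ of $\lambda$. Since $\lambda$ is strict, we have
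\[
t_q/\iota(t_q)\longrightarrow e\qquad(q\to\infty).
\]

Choose $p\in U$ with $\iota(p)=1/2$, and put $u=2e-1$. Then $u^2=1$. Since $ep=e/2$, we also have $e-up=p$. Consequently, for $u'=u$, the three elements
\begin{equation}\label{three}
e-u'^{\,2}up,\qquad u'up,\qquad e-up
\end{equation}
are all equal to $p$. They therefore lie in $U$ for every $u'$ close to $u$. We fix such a $u'$ of the form $\theta/M$, where $\theta\in\Ocal$, $\iota(\theta)>0$ and $M$ is a positive integer.

For each $q$, choose $\zeta_q\in\Ocal$ at a bounded distance from $\iota(t_q)up/M^2$, and put
\[
A^{(q)}=\begin{bmatrix}t_q-\theta^2\zeta_q&M\theta\zeta_q\\ M\theta\zeta_q&t_q-M^2\zeta_q\end{bmatrix},\qquad
w=\begin{bmatrix}M\\ \theta\end{bmatrix}.
\]
Then $A^{(q)}w=t_qw$. After division by $\iota(t_q)$, the entries of $A^{(q)}$ converge to the elements \eqref{three}. Hence we can fix $q\ge N$ such that they lie in $U\cap\Ocal$. In other words, each entry is a combination of $1,t_1,\dots,t_{N-1}$ with positive integer coefficients. Replacing each $t_j$ in these combinations by $z^j+z^{-j}$ gives the required $A(z)$.
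\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Clearly (3) implies (1), and (1) implies (2) by Theorem \ref{eigen}. Assume (2). By Lemmas \ref{power} and \ref{matrix}, there are $k$, $q$ and $A(z)$ such that the hypotheses of Lemma \ref{loop} hold for $\lambda^k$. Then they hold for $\lambda$ with $kq$ and $A(z^k)$. We get a loop whose tropical eigenvalues are exactly $\lambda^{\pm1}$. Now (3) follows from Theorems \ref{eigen} and \ref{entropy}.
\end{proof}

\section{Entropy for two classes of recurrences}
In this section, we apply Theorems \ref{eigen} and \ref{entropy} to
\begin{itemize}
\item the recurrences of period one of Fordy and Marsh;
\item the $T$-systems of bipartite recurrent quivers.
\end{itemize}

\subsection{Recurrences of period one}
Let $p_1,\dots,p_{n-1}$ be integers with $p_j=p_{n-j}$. By \cite{fm}, the recurrence
\begin{equation}\label{FM}
x_{m+n}x_m=\prod_{j=1}^{n-1}x_{m+j}^{[p_j]_+}+\prod_{j=1}^{n-1}x_{m+j}^{[-p_j]_+}
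\end{equation}
is the iteration of $\phi_\Acal$ for a loop $\phi$ consisting of one mutation and a cyclic relabeling. We put
\[
P_\pm(z)=z^n+1-\sum_{j=1}^{n-1}[\pm p_j]_+z^j.
\]
The following formula was conjectured by Fordy and Hone \cite{fh}. Sign-stable cases were treated in \cite{ik}.

\begin{theorem}\label{FH}
The algebraic entropy of \eqref{FM} is $\log\rho_0$, where $\rho_0$ is the largest modulus of a root of $P_+P_-$.
\end{theorem}
\begin{proof}
An eigenvector of $\phi_\tr$ with eigenvalue $\rho$ is a nonzero multiple of $(1,\rho,\dots,\rho^{n-1})$, and $\rho$ must be a root of $P_+$ or $P_-$. These polynomials are reciprocal, so $\lambda(\phi)\le\rho_0$. We may therefore assume that $\rho_0>1$.

Let $P\in\{P_+,P_-\}$ have a root of modulus $\rho_0$. Then $P$ is neither $z^n+1$ nor $z^n-z^{n/2}+1$. Hence $P=(1-z^j)(1-z^{n-j})-R(z)$ for some $0<j<n$ and some polynomial $R$ with nonnegative coefficients and $R(0)=0$. It follows that the Taylor coefficients of $1/P$ are nonnegative. By Pringsheim's theorem, $P(\rho_0^{-1})=0$, and so $P(\rho_0)=0$.

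Neither $P_+$ nor $P_-$ has a root greater than $\rho_0$. Thus $\min(P_+(\rho_0),P_-(\rho_0))=0$, which says that $(1,\rho_0,\dots,\rho_0^{n-1})$ is an eigenvector of $\phi_\tr$. Therefore $\rho_0=\lambda(\phi)=\delta(\phi_\Acal)$.
\end{proof}

\subsection{Bipartite $T$-systems}
Let $Q$ be a connected quiver whose vertices are colored white and black, with each arrow joining two different colors. It is \emph{recurrent} if mutating at all vertices of either color just reverses all arrows. Let $\Gamma$ and $\Delta$ be the symmetric adjacency matrices of the arrows starting at white and at black vertices, respectively. The recurrence condition means that $\Gamma\Delta=\Delta\Gamma$. Mutating at all white vertices and then at all black vertices is a loop $\phi$, and the iteration of $\phi_\Acal$ is the \emph{$T$-system} of $Q$.

A \emph{weakly subadditive labeling} is a positive vector $\nu$ with $\Gamma\nu\le2\nu$ and $\Delta\nu\le2\nu$. Galashin and Pylyavskyy \cite{gp} proved that zero entropy implies the existence of such a labeling, and they conjectured the converse.

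\begin{theorem}\label{GP}
Let $r$ be the larger of the spectral radii of $\Gamma$ and $\Delta$. Then
\[
\delta(\phi_\Acal)=\delta(\phi_\Xcal)=\tau^2,\qquad\text{where }\tau\ge1\text{ and }\tau+\tau^{-1}=\max(r,2).
\]
In particular, the $T$-system has zero entropy if and only if $Q$ has a weakly subadditive labeling.
\end{theorem}
\begin{proof}
The Perron eigenvalue of $\Gamma+\Delta$ is simple, so its positive eigenvector $\nu$ is an eigenvector of both $\Gamma$ and $\Delta$. The corresponding eigenvalues are their spectral radii. Hence a weakly subadditive labeling exists if and only if $r\le2$.

Let $s>0$ and $v\in\RR^n$. Put $w_i=v_i$ for white $i$ and $w_i=v_i/s$ for black $i$. Then $\phi_\tr(v)=s^2v$ if and only if
\[
(s+s^{-1})w=\max(\Gamma w,\Delta w).
\]
If $w\ne0$, then a vertex which maximizes $|w_i|/\nu_i$ shows that $s+s^{-1}\le r$. If $r\ge2$, then $w=\nu$ is a solution for $s=\tau$. The result follows from Theorems \ref{eigen} and \ref{entropy}.
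\end{proof}

\subsection{An example}
The factor $m^d$ in Theorem \ref{growth} cannot be omitted, although it does not appear for pseudo-Anosov mapping classes.

\begin{example}
Let $Q$ be the oriented $4$-cycle with $b\ge2$ arrows on each side, and let $\phi$ be the loop of Theorem \ref{GP}. We number the half-steps of $\phi,\phi^2,\dots$ by $j=0,1,2,\dots$. Let $\gamma_j$ be the sum of the entries of either $c$-vector mutated at the half-step $j$, and let $\varphi_j$ be the sum of the entries of either $f$-vector created there. By \eqref{crec}, we have $\gamma_{j+1}=b\gamma_j-\gamma_{j-1}$ with $\gamma_{-1}=-1$ and $\gamma_0=1$. All these $c$-vectors are positive, both for $B$ and for $-B$. So \eqref{psi} gives $\varphi_j=b\varphi_{j-1}-\varphi_{j-2}+\gamma_j$, and
\[
\sum_{j\ge0}\varphi_jz^j=\frac{1+z}{(1-bz+z^2)^2},\qquad a_m=2(\varphi_{2m-1}+\varphi_{2m-2}).
\]
For $b=2$, we obtain $a_m\asymp m^3$. For $b\ge3$, we obtain $a_m\asymp m\lambda^m$ with $\lambda=\big((b+\sqrt{b^2-4})/2\big)^2$, in agreement with Theorem \ref{GP}.
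\end{example}

\end{document}
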